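\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\newtheorem*{thmA}{Coexistence Theorem}
\newtheorem*{thmB}{Slice Theorem}
\newtheorem*{thmC}{Forward Equidistribution Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\Li}{L_{\rm inv}}
\newcommand{\Ws}{\mathcal W^s}
\newcommand{\Wl}{\mathcal W^s_{\rm loc}(\mathrm B)}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\eps}{\epsilon}
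\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\artanh}{artanh}

\begin{document}

\title[Laminar structure of Lee-Yang-Fisher zeros]{Lee-Yang-Fisher zeros for Migdal-Kadanoff lattices:\\ laminar structure and phase coexistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The zeros of the Ising partition function in complex field and complex temperature form an algebraic curve, the Lee-Yang-Fisher zeros. For the Diamond Hierarchical Lattice (DHL), Bleher, Lyubich and Roeder showed that the limiting distribution of these curves is given by the Green current of the renormalization transformation, and they asked whether this current has a geometric structure. We determine the structure, for the DHL and for every other Migdal-Kadanoff lattice. The current is laminar, and all of its mass lies on a $C^\infty$ Levi-flat hypersurface along which the two magnetized phases coexist. The Lee-Yang zeros at every complex temperature, and the Fisher zeros at every field with $z^4\neq 1$, concentrate on smooth arcs with a smooth density, apart from atoms that occur for countably many parameter values. Thus the fractal distribution found at zero field is exceptional. The main step is to find the limit of the normalized push-forwards of an arbitrary closed positive current, for maps that have indeterminate points and large topological degree. We also prove that the critical point of the DHL lies in the support of the measure of maximal entropy.
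\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Lee-Yang-Fisher zeros}
The partition function of the Ising model on a finite graph is, after clearing denominators, a polynomial $Z(z,t)$ in a field-like variable $z$ and a temperature-like variable $t$. Its zeros in $z$ for fixed $t$ are the \emph{Lee-Yang zeros} \cite{LY}, and its zeros in $t$ for fixed $z$ are the \emph{Fisher zeros} \cite{F}. Both are slices of the curve $\{Z=0\}$ of \emph{Lee-Yang-Fisher (LYF) zeros}. Along a growing sequence of graphs, the limiting distribution of these curves is a closed positive $(1,1)$-current. Its potential is the free energy, and its support is the complex phase diagram of the model.

There are two familiar pictures of such a limit. The first comes from first order transitions: two phases compete, and the zeros spread with a smooth density along the real hypersurface where they coexist. This has been justified for many lattice models in perturbative regimes \cite{BBCKK}. The second comes from hierarchical lattices, whose Fisher zeros at zero field are distributed on a fractal Julia set \cite{DDI,BL}.

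We show that for the classical hierarchical lattices the first picture accounts for all of the mass of the limiting current, with no restriction on the complex parameters.

\subsection{Migdal-Kadanoff lattices}
Fix integers $k,l\geq 2$ and put $d=kl$. Let $\Gamma$ consist of two marked vertices joined by $k$ disjoint chains of $l$ edges each. Starting from a single edge $\Gamma_0$, we obtain $\Gamma_{n+1}$ by substituting $\Gamma$ for each edge of $\Gamma_n$. These are the lattices on which the Migdal-Kadanoff renormalization is exact \cite{BO}. The DHL is the case $k=l=2$.

The renormalization is a rational map $R$ of $\CP^2$ of degree $d$, written in \S\ref{S:model} in homogeneous coordinates $[U:V:W]$. The physical parameters enter through
\[
\Psi(z,t)=[1:zt:z^2].
\]
The map $R$ has two invariant lines: the zero temperature line $L_0=\{V=0\}$ and the zero field line $\Li=\{U=W\}$. On $L_0$ lie two superattracting fixed points, $e=[1:0:0]$ and $e'=[0:0:1]$. Their basins $\Ws(e)$ and $\Ws(e')$ are the two magnetized phases, and within $L_0$ they are separated by the circle $\mathrm B=\{V=0,\ |U|=|W|\}$. We denote the Green current of $R$ by $S$.

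For the DHL, Bleher, Lyubich and Roeder proved two main results. In \cite{BLR1} they showed, by establishing partial hyperbolicity on a real invariant cylinder, that the Lee-Yang measure is absolutely continuous at real temperatures. In \cite{BLR2} they showed that the LYF zeros equidistribute to $\frac12\Psi^*S$, and they extended this to $l=2$ and any $k$. (A dynamical approach of this kind was also taken in \cite{DSM}.) They observed that $S$ is uniformly laminar near $\mathrm B$ but not everywhere, and asked whether it is laminar, or at least woven \cite[Problem C.2]{BLR2}. Our first result answers this question.

\begin{thmA}
Let $k,l\geq2$. There is a locally closed $C^\infty$ real hypersurface $\MM\subset\CP^2$, open and dense in $\supp S$, with the following properties.
\begin{itemize}
\item[(i)] $S$ has no mass outside $\MM$.
\item[(ii)] $\MM$ is smoothly foliated by complex curves. Near each point of $\MM$, the current $S$ is the integral of the leaves with respect to a transverse measure with positive $C^\infty$ density.
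\item[(iii)] Near each point of $\MM$, one side of $\MM$ lies in $\Ws(e)$ and the other lies in $\Ws(e')$. The orbit of each point of $\MM$ converges to $\mathrm B$.
\end{itemize}
In particular, $S$ is laminar.
\end{thmA}

In physical terms, almost every zero lies at a first order transition between the two magnetized phases. For odd $l$ there is a third, antiferromagnetic, phase (see \S\ref{SS:inv}). The theorem shows that its boundary carries no mass.

\subsection{Lee-Yang and Fisher zeros}
A statement about a current only controls almost all of its slices, whereas one would like to fix a particular temperature or field. We obtain a result for individual curves.

Call an irreducible algebraic curve \emph{exceptional} if some iterate of $R$ maps it onto $\Li$. There are countably many such curves. Let $I_\infty$ be the countable set of points whose orbit hits an indeterminate point of $R$. Let $\hat Z_n$ be the homogeneous partition function of $\Gamma_n$, a polynomial of degree $d^n$.

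\begin{thmB}
Let $A\subset\CP^2$ be an irreducible curve that is not exceptional, and let $\iota:\tilde A\to A$ be its normalization. Then the measure $\mu_A=\iota^*S$ is the sum of
\begin{itemize}
\item[(a)] an atomic measure carried by $\iota^{-1}(I_\infty)$, and
\item[(b)] a measure with positive $C^\infty$ density with respect to length on a $C^\infty$ real one-dimensional submanifold $\mathcal A\subset \tilde A$, which is open in $\supp\mu_A$.
\end{itemize}
Either part may vanish. If $\hat Z_n\not\equiv0$ on $A$ for all large $n$, then the zeros of $\hat Z_n$ on $\tilde A$, each weighted by $d^{-n}$, converge to $\mu_A$.
\end{thmB}

\begin{cor}\label{C:phys}
Let $k,l\geq 2$.
\begin{itemize}
\item[(i)] For every $t\in\C^*$ the Lee-Yang zeros, and for every $z\in\C^*$ with $z^4\neq1$ the Fisher zeros, have a limiting distribution. It consists of atoms and of a measure with positive smooth density on countably many smooth arcs. Atoms occur only for countably many values of $t$, respectively $z$.
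\item[(ii)] For $0<t<1$ the Lee-Yang measure is absolutely continuous on the unit circle. It is carried by an open set on which its density is positive and $C^\infty$.
\end{itemize}
\end{cor}

So the fractal distribution of \cite{DDI} is replaced by a rectifiable one in an arbitrarily weak field. Part (ii) extends the absolute continuity theorem of \cite{BLR1} from the DHL to all Migdal-Kadanoff lattices, by a different method. We do not recover the finer results of \cite{BLR1} on critical exponents and on the set where the density vanishes.

For the DHL we also prove, in \S\ref{S:DHL}, that the Julia set is the common boundary of the two basins, and that the critical fixed point lies in the support of the measure of maximal entropy. The second statement answers the question about this point in \cite[Problem C.3]{BLR2}. The conjecture of \cite{BLR2} that the DHL has no other Fatou components remains open. We only prove that their boundaries would carry no mass.

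\subsection{Equidistribution of forward images}
The equidistribution theorems of \cite{BLR2} concern preimages of curves. The results above rest on a theorem about images.

\begin{thmC}
Let $\Theta$ be a closed positive $(1,1)$-current of mass one on $\CP^2$. Then
\[
d^{-n}(R_*)^n\Theta\longrightarrow(1-\kappa)[L_0]+\kappa[\Li]
\]
for some $\kappa\in[0,1]$, and $\kappa=0$ if and only if $\Theta$ charges no exceptional curve.
\end{thmC}

Let us compare this with earlier work. Convergence of push-forwards and laminarity of the Green current are known for H\'enon maps \cite{BLS} and, more generally, for stable maps whose topological degree is smaller than their first dynamical degree \cite{DDG}. Our maps have topological degree $lk^2>d$. For holomorphic maps of $\CP^2$, which also have large topological degree, there are results within a trapping region or a basin \cite{BJ,Di,Da} and for postcritically finite maps \cite{dT}. However, the Green current can fail to be laminar even away from the support of the equilibrium measure \cite{Du}. A recent study of the renormalization map of the basilica group \cite{BDGL} obtains laminar real currents from an invariant cone field, as in \cite{BLR1}.

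We use neither cone fields nor bounds on the genus, and we need no information on the orbits of the free critical curves. We use the fact that $R$ collapses a curve to the point $b_0=L_0\cap\Li$ of $\mathrm B$. Every curve meets the collapsed one, so at each step some mass should be captured by the stable set of $\mathrm B$. The difficulty is that the stable leaf through $b_0$ lies in the invariant algebraic curve $\Li$. Mass can stay close to $\Li$ for an arbitrarily long time, and almost none of it is captured meanwhile.

To handle this, we sum the push-forwards over time. If the sum diverges away from the two lines, rescaling produces a nonzero invariant current on $\C^2=\CP^2\sm\Li$ that misses the stable leaves. Its mass may be infinite, but it grows slowly because $\Li$ is repelling on average. A Liouville theorem shows that there is no such current. The scheme of a drift inequality followed by a rescaled occupation measure is borrowed from the theory of Markov chains \cite{MT}.

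\subsection{Structure of the paper}
In \S\ref{S:model} we write down the renormalization, and in \S\ref{S:global} we study it near the two invariant lines. The drift inequality is proved in \S\ref{S:mass} and the Liouville theorem in \S\ref{S:liou}. They are combined in \S\ref{S:forward} to prove the Forward Equidistribution Theorem. The Slice Theorem, the Coexistence Theorem and Corollary \ref{C:phys} are derived in \S\ref{S:slices}, and \S\ref{S:DHL} is devoted to the DHL. Appendix \ref{A:pot} states the classical facts that we use, and Appendix \ref{A:prob} lists open problems.

\subsection{Basic notation and terminology}
We write $\ddc=\frac i\pi\partial\bar\partial$, and ``psh'' for plurisubharmonic. The Fubini-Study form $\omega=\ddc\log\|x\|$ has mass one. A \emph{current} is a closed positive $(1,1)$-current unless we say otherwise, and $\|\Theta\|_K=\int_K\omega\wedge\Theta$. The letter $C$ denotes constants that may change from line to line.

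\section{Description of the model}\label{S:model}

\subsection{The renormalization transformation}
We follow the conventions of \cite{BLR1,BLR2}, in which the field at a vertex is proportional to its valence. An edge then has weight $1$, $zt$ or $z^2$ when its spins are $++$, $+-$ or $--$. Fixing the two marked spins of $\Gamma_n$ gives a symmetric matrix $M=\left(\begin{smallmatrix}U&V\\V&W\end{smallmatrix}\right)$ of conditional partition functions. Joining graphs in series multiplies these matrices, and joining them in parallel multiplies their entries. So the passage from $\Gamma_n$ to $\Gamma_{n+1}$ is given by
\[
\hat R=\hat Q\circ\hat g,\qquad \hat g(M)=M^l,\qquad \hat Q(U,V,W)=(U^k,V^k,W^k),
\]
and the partition function is
\[
\hat Z_n=(U+2V+W)\circ\hat R^n,\qquad Z_n(z,t)=\hat Z_n(1,zt,z^2).
\]
Let $R=Q\circ g$ be the induced maps of $\CP^2$.

It is convenient to use $P=(U+W)/2$ and $D=(U-W)/2$, with the norm $\|x\|^2=|P|^2+|D|^2+|V|^2$. The eigenvalues of $M$ are $P\pm\rho$, where $\rho^2=D^2+V^2$. In these coordinates
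\begin{equation}\label{E:g}
\hat g(P,D,V)=(\alpha,\beta D,\beta V),\qquad\text{where}\quad \alpha\pm\rho\beta=(P\pm\rho)^l .
\end{equation}
Here $\alpha$ and $\beta$ are real polynomials in $P$ and $\rho^2$. As polynomials in $P$, $\alpha$ is monic of degree $l$ and $\beta=lP^{l-1}+\cdots$. Thus $g$ preserves the function $V/D$ and collapses the curve $\{\beta=0\}$ to the point $b_0=\{D=V=0\}$. The indeterminate points of $g$, and of $R$, are the two nilpotent matrices
\[
a_\pm=\{P=0,\ D=\pm iV\}.
\]
The lines $L_0=\{V=0\}$ and $\Li=\{D=0\}$ avoid $a_\pm$ and are forward invariant under both $g$ and $Q$. We put
\[
\Omega=\CP^2\sm(L_0\cup\Li).
\]

\subsection{The Green current}
Since $\hat R(U,0,W)=(U^d,0,W^d)$, the components of $\hat R^n$ have no common zero on $L_0$, and hence no common factor. So $R$ is algebraically stable. By \cite[Thm.~1.6.1]{Si}, the limit $G=\lim d^{-n}\log\|\hat R^n\|$ is psh on $\C^3$ and satisfies $G\circ\hat R=dG$. The Green current is $S=\omega+\ddc q$, where
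\begin{equation}\label{E:q}
q=G-\log\|x\|=\sum_{j\geq0}d^{-j}q_1\circ R^j,\qquad q_1=\tfrac1d\log\|\hat Rx\|-\log\|x\|.
\end{equation}
The series converges uniformly on any forward invariant compact set that avoids $a_\pm$. The current $S$ vanishes on the basin of an attracting fixed point.

\section{Global properties of the RG transformation}\label{S:global}

\subsection{The zero temperature line}
Let $h_0=\log(\|x\|/|V|)$. Since $V\circ\hat R=\beta^kV^k$ and $k\geq2$, for large $r_0\geq 1$ the neighborhood $\NN=\{h_0>r_0\}$ of $L_0$ has closure disjoint from $a_\pm$, and
\begin{equation}\label{E:trap}
h_0\circ R\geq\tfrac32h_0\quad\text{on }\overline\NN .
\end{equation}
Put $\xi=W/U$. For the DHL, the smoothness asserted in the next lemma was proved in \cite[\S3.4]{BLR2}. It cannot be improved to real analyticity \cite{KR}.

\begin{lem}\label{L:bott}
If $r_0$ is large, there is a $C^\infty$ map $\Xi:\NN\to\CP^1$, even in $V$, equal to $\xi$ on $L_0$ and to $1$ on $\Li\cap\NN$, with the following properties.
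\begin{itemize}
\item[(a)] $\{|\Xi|<1\}\subset\Ws(e)$ and $\{|\Xi|>1\}\subset\Ws(e')$. The set $\Wl:=\{|\Xi|=1\}$ is forward invariant, and $\Xi\circ R=\Xi^d$ near it.
\item[(b)] At each point of $\Wl$ the differential of $\Xi$ is nonzero and complex linear. The sets $\Delta_\theta=\{\Xi=e^{i\theta}\}$ are holomorphic discs transverse to $L_0$.
\item[(c)] $S=\frac1{2\pi}\int_0^{2\pi}[\Delta_\theta]\,\dd\theta$ in $\NN$.
\end{itemize}
\end{lem}

\begin{proof}
On $\NN$ the map $\xi\circ R$ is within $O(e^{-h_0})$ of $\xi^d$ in the spherical metric. So the parts $\{|\xi|\leq1/2\}$ and $\{|\xi|\geq2\}$ of $\NN$ are attracted to $e$ and $e'$. On the part $\{1/4<|\xi|<4\}$ the function
\[
\eta=\log(\xi\circ R/\xi^d)
\]
is holomorphic and even in $V$, and it vanishes on $L_0$ and $\Li$. Let $\eta_1=\chi(|\xi|)\eta$, where $\chi$ is smooth, equal to $1$ on $[1/2,2]$, and compactly supported in $(1/4,4)$. Define
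\[
\Xi=\xi\exp\sum_{n\geq0}d^{-n-1}\,\eta_1\circ R^n .
\]
The derivative of $R^n$ is at most $C^n$ near $\overline\NN$, while $e^{-h_0}\circ R^n\leq\exp(-(3/2)^n)$. By Cauchy's estimates on balls of radius comparable to $C^{-n}$, the derivatives of order $j$ of $\eta_1\circ R^n$ are $O(C_j^n\exp(-(3/2)^n))$. So $\Xi$ is smooth. The function $\log(\Xi/\xi)$ vanishes to second order along $L_0$, so after increasing $r_0$ it is $C^1$-small on $\NN$.

The definition gives $\Xi\circ R=\Xi^d$ on $\{1/2\leq|\xi|\leq2\}$, and (a) follows. The orbit of a point of $\Wl$ stays in $\{1/2<|\xi|<2\}$, so each term of the series is holomorphic near that point. Thus $\bar\partial\Xi=0$ on $\Wl$. The level sets $\Delta_\theta$ are smooth discs, $C^1$-close to the discs $\{\xi=e^{i\theta}\}$, and have complex tangent planes. This proves (b).

By (a), $S|_\NN$ is supported on $\Wl$. By the support theorem (A2) of Appendix \ref{A:pot}, it equals $\int[\Delta_\theta]\,\dd m(\theta)$ for some measure $m$. Restricting to $L_0$, where $G=\log\max(|U|,|W|)$, we find $\dd m=\dd\theta/2\pi$.
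\end{proof}

We fix such an $\NN$ from now on.

\subsection{The zero field line}\label{SS:inv}
In the coordinate $u=P/V$ on $\Li$, the restriction of $R$ is the map $R(u)=(\alpha/\beta)^k$ of degree $d$. Let $\nu=S\wedge[\Li]$ be its measure of maximal entropy. The point $b_0$, where $u=\infty$, is superattracting within $\Li$. Consider the point $o=[0:1:0]$, where $u=0$.
\begin{itemize}
\item If $l$ is even, then $R(o)=b_0$. We put $\OO=\emptyset$.
\item If $l$ is odd, then $o$ is a superattracting fixed point of $R$ in $\CP^2$, the antiferromagnetic phase. We let $\OO$ be a small ball around $o$, contained in its basin, with $R(\overline\OO)\subset\OO$.
\end{itemize}
In both cases $\supp\nu$ is a compact subset of $\{u\neq0,\infty\}$, disjoint from $\overline\NN\cup\overline\OO$.

We measure closeness to the two lines by
\[
H=\log\frac{\|x\|^2}{|DV|}.
\]
Write $(DV)\circ\hat R=DV\Lambda$ with $\Lambda$ a polynomial. Then
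\begin{equation}\label{E:lambda}
e^{-H}\circ R=e^{-H}e^{\lambda},\qquad \lambda=\log|\Lambda|+2\log\|x\|-2\log\|\hat Rx\| .
\end{equation}
The function $\lambda$ is continuous away from $a_\pm$, with values in $[-\infty,\infty)$.

\begin{lem}\label{L:exp}
Every pole of $\lambda$ on $\Li$ is mapped by $R^2$ into $\NN\cup\OO$. Moreover,
\[
\int\lambda\,\dd\nu=\log k .
\]
\end{lem}

\begin{proof}
By \eqref{E:g}, $\Lambda=k\alpha^{k-1}\beta^{k+1}V^{k-1}$ on $\Li$. Its zeros are mapped by $R$ to $b_0$ or to $o$, which gives the first claim. With $\ell(u)=\log(1+|u|^2)$, we have on $\Li$
\[
\lambda=\log k+\tfrac{k-1}k\log|R(u)|+\ell(u)-\ell(R(u)).
\]
Since $\nu$ is invariant, it remains to show that $J=\int\log|u|\,\dd\nu$ vanishes. The preimages of $c\in\C$ are the roots of the monic polynomial $\alpha^k-c\beta^k$. At $u=0$ we have $(\alpha,\beta)=(1,0)$ for even $l$ and $(\alpha,\beta)=(0,1)$ for odd $l$. So the product of the roots has modulus $1$ or $|c|$, respectively. Since $R^*\nu=d\cdot\nu$, we get $d\cdot J=0$ or $d\cdot J=J$. In both cases $J=0$.
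\end{proof}

\subsection{Push-forward of currents}\label{SS:push}
Let $\pi$ be a sequence of blow-ups over $a_\pm$ such that $\tilde g=g\circ\pi$ is holomorphic. We put $g_*\Theta=\tilde g_*\pi^*\Theta$ and $R_*=Q_*g_*$. The operator $R_*$ multiplies mass by $d$, and $R_*[\Li]=d[\Li]$.

The two lines are forward invariant and avoid $a_\pm$. So the same formulas define $g_*$, $Q_*$ and $R_*$ on currents that are given only on $\Omega$, or only on $\CP^2\sm\Li$. These operators are weakly continuous by (A1).

\section{Mass estimates}\label{S:mass}

\subsection{A truncated Green current}
The potential $q$ has poles on $I_\infty$. We replace it by a continuous potential that has the same invariance near the two lines.

\begin{lem}\label{L:trunc}
There are a current $\tilde S=\omega+\ddc\tilde q$ with $\tilde q$ continuous, and an open neighborhood $\UU\subset\CP^2\sm\{a_\pm\}$ of $\overline\NN\cup\overline\OO\cup\Li$, such that $\tilde q=q$ on $\overline\NN\cup\overline\OO\cup\Li$ and $R^*\tilde S=d\cdot\tilde S$ on $\UU$.
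\end{lem}

\begin{proof}
The set $\overline\NN\cup\overline\OO\cup\Li$ is compact, forward invariant and disjoint from $a_\pm$. So $q>-c_0$ on it for some constant $c_0$. Consider the operator
\[
v\mapsto\max\bigl(q_1+d^{-1}v\circ R,\ -c_0\bigr).
\]
Its value is $-c_0$ near $a_\pm$, where $q_1\to-\infty$. It is therefore a contraction of the space of continuous $\omega$-psh functions with the sup norm. Let $\tilde q$ be the fixed point and let $\UU=\{\tilde q>-c_0\}$.

Iterating the inequality $\tilde q\geq q_1+d^{-1}\tilde q\circ R$ shows that $\tilde q\geq q>-c_0$ on the above compact set. So this set lies in $\UU$. On $\UU$ the inequality is an equality, and both claims follow.
\end{proof}

For a current $\Theta$ of mass one, put
\[
\Theta_n=d^{-n}(R_*)^n\Theta,\qquad\sigma_n=\tilde S\wedge\Theta_n,\qquad m_n=\sigma_n(\NN).
\]
The $\sigma_n$ are probability measures that vanish on $\OO$. With $\tilde R=Q\circ\tilde g$, the projection formula reads $\sigma_{n+1}=d^{-1}\tilde R_*(\tilde R^*\tilde S\wedge\pi^*\Theta_n)$. Hence
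\begin{equation}\label{E:markov}
\sigma_{n+1}\geq R_*(\sigma_n|_\UU).
\end{equation}
In particular, $m_n$ increases to a limit $m_\infty\leq1$.

\begin{lem}\label{L:shell}
For $0<b\leq1/2$ we have $\sum_n\int_\NN e^{-bh_0}\,\dd\sigma_n\leq C\log(1/b)$.
\end{lem}

\begin{proof}
Let $\NN_j=\{h_0>(3/2)^jr_0\}$. By \eqref{E:trap} and \eqref{E:markov}, $\sigma_{n+1}(\NN_{j+1})\geq\sigma_n(\NN_j)$. So
\[
\sigma_n(\NN_j\sm\NN_{j+1})\leq\sigma_{n+1}(\NN_{j+1})-\sigma_n(\NN_{j+1}),
\]
and the sum of the left side over $n$ is at most $1$. The required sum is thus at most $\sum_j\exp(-b(3/2)^j)\leq C\log(1/b)$.
\end{proof}

\subsection{Slowly varying weights}
For $a,b>0$ let
\[
f_{a,b}=(|D|/\|x\|)^a\,(|V|/\|x\|)^b,\qquad f_\eps=f_{\eps,\eps}=e^{-\eps H}.
\]

\begin{lem}\label{L:weight}
There is $\eps_0\in(0,1)$ with the following property. Let $a+b\leq\eps_0$, let $f=f_{a,b}$, let $\Theta$ be a current on $\CP^2$, and put $w=\int f\,\omega\wedge\Theta$. Then:
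\begin{itemize}
\item[(i)] $w/2\leq\int f\,\tilde S\wedge\Theta\leq2w$;
\item[(ii)] $|\langle f\Theta,\dd\zeta\rangle|\leq C_\zeta\sqrt{a+b}\;w$ for every smooth $1$-form $\zeta$;
\item[(iii)] $|\int Ff\,\ddc v\wedge\Theta|\leq C_F\|v\|_\infty w$ for every smooth function $F$ and every continuous quasi-psh function $v$.
\end{itemize}
\end{lem}

\begin{proof}
Put $s=a+b$. Replace $|D|^2$ and $|V|^2$ in the definition of $f$ by $|D|^2+\delta\|x\|^2$ and $|V|^2+\delta\|x\|^2$. The resulting functions converge uniformly to $f$ as $\delta\to0$. So we may assume that $f$ is smooth and positive, with $\ddc\log f\geq-s\omega$. Then
\[
\ddc f\geq f^{-1}\,\dd f\wedge\dd^cf-sf\omega,\qquad \int\ddc f\wedge\Theta=0 .
\]
It follows that $\int f^{-1}\dd f\wedge\dd^cf\wedge\Theta\leq sw$, and that $\ddc f\wedge\Theta$ has total variation at most $2sw$. By Cauchy-Schwarz, $\dd f\wedge\Theta$ has mass at most $C\sqrt s\,w$. This gives (ii).

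These bounds also show that $\ddc(Ff)\wedge\Theta$ has total variation at most $C_Fw$, and (iii) follows by integrating by parts. Finally,
\[
\Bigl|\int f\,\tilde S\wedge\Theta-w\Bigr|=\Bigl|\int\tilde q\,\ddc f\wedge\Theta\Bigr|\leq2s\|\tilde q\|_\infty w,
\]
which gives (i).
\end{proof}

The next lemma says that mass which is close to $\Li$, and not close to $L_0$, is distributed almost like $\nu$.

\begin{lem}\label{L:equi}
Let $F$ be a continuous function on $\CP^2$ with $\int F\,\dd\nu=\log k$. There are a compact set $K\subset\Omega$ and constants $C,\eps_1>0$ such that for every current $\Theta$ and every $0<\eps\leq\eps_1$, the measure $\sigma=\tilde S\wedge\Theta$ satisfies
\[
\int f_\eps F\,\dd\sigma\geq\frac{\log k}2\int f_\eps\,\dd\sigma-C\Bigl(\int_\NN f_\eps\,\dd\sigma+\|\Theta\|_K\Bigr).
\]
\end{lem}

\begin{proof}
Suppose not. Take compact sets $K_j$ exhausting $\Omega$. There are $\eps_j\to0$ and currents $\Theta^j$ that violate the inequality with $K=K_j$ and $C=j$. Write $f^j=f_{\eps_j}$ and $\sigma^j=\tilde S\wedge\Theta^j$, and scale $\Theta^j$ so that $\int f^j\,\dd\sigma^j=1$. Then
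\[
\int_\NN f^j\,\dd\sigma^j\to0,\qquad\|\Theta^j\|_{K_j}\to0,\qquad\int f^jF\,\dd\sigma^j\leq\frac{\log k}2 .
\]
By Lemma \ref{L:weight}(i) and (ii), a subsequence of $f^j\Theta^j$ converges to a closed positive current $\Theta^\infty$. It vanishes on $\Omega$, so $\Theta^\infty=s_0[L_0]+s_1[\Li]$.

Approximate $\tilde q$ uniformly by smooth functions and apply Lemma \ref{L:weight}(iii) to the difference. This shows that $f^j\sigma^j\to\tilde S\wedge\Theta^\infty$. The limit is a probability measure with no mass in the open set $\NN$. So $s_0=0$ and the limit is $\nu$. We obtain $\log k\leq\frac12\log k$, a contradiction.
\end{proof}

\subsection{The drift inequality}
For $\Theta$ of mass one and $\eps>0$, put
\[
E_n=m_n+\int_{\CP^2\sm\NN}f_\eps\,\dd\sigma_n\in[0,1].
\]

\begin{prop}\label{P:drift}
There are a compact set $K\subset\Omega$ and constants $C>0$ and $0<\eps_1\leq\min(1/4,\eps_0/2)$ such that for all $0<\eps\leq\eps_1$ and $0\leq p\leq N$,
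\[
\frac{\eps\log k}2\sum_{n=p}^N\int f_\eps\,\dd\sigma_n\leq E_{N+1}-E_p+C\Bigl(\sum_{n=p}^N\|\Theta_n\|_K+m_\infty-m_p+\eps\log\frac1\eps\Bigr).
\]
\end{prop}

\begin{proof}
Consider the open set
\[
\ZZ=\{x\in\UU:\ R(x)\in\UU,\ R^2(x)\in\NN\cup\OO\}.
\]
It contains $\NN$ and is disjoint from $\supp\nu$. By Lemma \ref{L:exp} it contains the poles of $\lambda$ on $\Li$. Applying \eqref{E:markov} twice, and recalling that $\sigma_{n+2}(\OO)=0$, we get $m_{n+2}\geq\sigma_n(\ZZ)$. That is,
\begin{equation}\label{E:Z}
\sigma_n(\ZZ\sm\NN)\leq m_{n+2}-m_n .
\end{equation}

The function $\lambda$ is finite and continuous near the compact set $\Li\sm\ZZ$. Choose an open neighborhood $\VV\subset\UU$ of this set and a continuous function $F$ on $\CP^2$ that equals $\lambda$ on $\VV$. Then $\int F\,\dd\nu=\log k$. Let $K$ be given by Lemma \ref{L:equi}, enlarged to contain a neighborhood of the compact set $\CP^2\sm(\VV\cup\ZZ)\subset\Omega$. Put $\mathcal B=\CP^2\sm(\VV\cup\NN)$. By \eqref{E:Z} and the Chern-Levine-Nirenberg inequality (A1),
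\begin{equation}\label{E:bad}
\sigma_n(\mathcal B)\leq C\|\Theta_n\|_K+m_{n+2}-m_n .
\end{equation}

Let $f^*$ equal $1$ on $\NN$ and $f_\eps$ elsewhere, so that $E_n=\int f^*\dd\sigma_n$. On $\NN$ we have $f^*\circ R=f^*$. On $\VV\sm\NN$, equation \eqref{E:lambda} gives
\[
f^*\circ R\geq f_\eps\circ R=f_\eps e^{\eps F}\geq f^*+\eps f_\eps F .
\]
Therefore \eqref{E:markov} yields
\begin{align*}
E_{n+1}-E_n&\geq\eps\int_{\VV\sm\NN}f_\eps F\,\dd\sigma_n-\sigma_n(\mathcal B)\\
&\geq\eps\int f_\eps F\,\dd\sigma_n-C\eps\int_\NN f_\eps\,\dd\sigma_n-C\sigma_n(\mathcal B).
\end{align*}
Apply Lemma \ref{L:equi} to the first term and \eqref{E:bad} to the last, and sum over $n$. Since $f_\eps\leq e^{-\eps h_0}$, Lemma \ref{L:shell} bounds the total contribution of the integrals over $\NN$ by $C\eps\log(1/\eps)$.
\end{proof}

\section{A Liouville theorem}\label{S:liou}

In this section we work in the chart $\C^2=\CP^2\sm\Li$, with coordinates
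\[
(X,Y)=(V/D,\ P/D).
\]
Here $L_0=\{X=0\}$, $\rho^2=1+X^2$, and $g(X,Y)=(X,\alpha/\beta)$. For a psh function $\varphi$ on $\C^2$, put
\[
g_*\varphi(X,Y')=\sum_{j=0}^{l-1}\varphi(X,Y_j),
\]
where the $Y_j$ are the roots of the monic polynomial $\alpha-Y'\beta$ in $Y$. This function is psh on $\C^2$ and is a potential of $g_*\ddc\varphi$.

\begin{thm}\label{T:liou}
Let $\varphi$ be psh on $\C^2$, with $\varphi\leq C(1+|X|+|Y|)^{1/4}$. Suppose that
\[
Q^*S\wedge\ddc g_*\varphi=0\quad\text{on }\ \mathcal B_0\sm\Li
\]
for some neighborhood $\mathcal B_0\subset Q^{-1}(\NN)$ of $b_0$ in $\CP^2$. Then $\ddc\varphi=0$.
\end{thm}

\begin{proof}
The idea is that the stable leaves near $b_0$, pulled back by $g$, are very large discs that follow the collapsed curve. A slowly growing function that is harmonic on these discs is bounded on a large part of them.

\smallskip\noindent
\emph{Step 1: the leaves near $b_0$.}
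Use the coordinates $\zeta=D/P$ and $\tau=V/P$ at $b_0$, and let $\vartheta=\log(\Xi\circ Q)$ with $\vartheta(b_0)=0$. This function is smooth and even in $\tau$. It vanishes on $\{\zeta=0\}$, and $\vartheta(\zeta,0)=k\log\frac{1-\zeta}{1+\zeta}$. In particular,
\begin{equation}\label{E:theta}
\vartheta=-2k\zeta+O\bigl(|\zeta|(|\zeta|+|\tau|)\bigr),
\end{equation}
and the derivatives of $\vartheta$ in $\tau$ and $\bar\tau$ are $O(|\zeta|)$.

The point $(X,Y)=(X,1/\zeta)$ has $\tau=X\zeta$. Fix a small $r>0$. For each $X$, on the disc $|\zeta|<r/(1+|X|)$, the differential of $\zeta\mapsto\vartheta(\zeta,X\zeta)$ is within $O(r)$ of multiplication by $-2k$. So for real $\theta$ with $0<|\theta|(1+|X|)<r$, the equation $\vartheta(\zeta,X\zeta)=i\theta$ has exactly one solution in this disc, and it satisfies $|\theta|/3k\leq|\zeta|\leq|\theta|/k$.

The solution is smooth in $(\theta,X)$, with nonzero derivative in $\theta$. It is holomorphic in $X$, because its graph lies in the complex curve $Q^{-1}(\Delta_\theta)$. It is even in $X$, so we write it as $\zeta_\theta(X^2)$.

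By Lemma \ref{L:bott}(c), the hypothesis, and Fubini's theorem, for almost every small $\theta$ the function
\begin{equation}\label{E:harm}
X\mapsto g_*\varphi\bigl(X,\,1/\zeta_\theta(X^2)\bigr)
\end{equation}
is harmonic on the disc $|X|<r/|\theta|-1$.

\smallskip\noindent
\emph{Step 2: pulling back by $g$.}
Define a psh function $\phi$ on $\C^2$ by
\[
\phi(X^2,Y)=\varphi(X,Y)+\varphi(-X,Y).
\]
It suffices to show that $\phi$ is constant.

If $Y=\rho\coth s$, then $\alpha/\beta=\rho\coth(ls)$ by \eqref{E:g}. So for $\zeta\neq0$ and $|\rho\zeta|<1$, the roots of $\alpha-\beta/\zeta$ are
\[
Y_j(\rho,\zeta)=\rho\,y_j(\rho\zeta),\qquad y_j(w)=\coth\frac{\artanh w+\pi ij}{l},\qquad 0\leq j<l .
\]
Each $Y_j$ is holomorphic, also at $\rho=0$.

Add \eqref{E:harm} to its reflection under $X\mapsto-X$. The result is an even harmonic function of $X$, hence a harmonic function of $X^2=\rho^2-1$. Thus for almost every small $\theta$, the sum
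\[
\sum_{j=0}^{l-1}\phi\bigl(\rho^2-1,\ Y_j(\rho,\zeta_\theta(\rho^2-1))\bigr)
\]
is harmonic on the disc $|\rho|<r_\theta:=r/(2|\theta|)$. Each term is subharmonic, so each term is harmonic. We keep the term $j=1$, and write
\[
\psi(\rho,\zeta)=\phi\bigl(\rho^2-1,\ \rho\,y_1(\rho\zeta)\bigr),\qquad v_\theta(\rho)=\psi\bigl(\rho,\zeta_\theta(\rho^2-1)\bigr).
\]

\smallskip\noindent
\emph{Step 3: a uniform bound.}
On the disc $|\rho|<r_\theta$ we have $|\rho\zeta_\theta|\leq1/2$, and $y_1$ is bounded on $\{|w|\leq1/2\}$. So $v_\theta\leq M_\theta:=C|\theta|^{-1/4}$ there. The value $v_\theta(0)=\phi(-1,0)$ does not depend on $\theta$. Harnack's inequality for $M_\theta-v_\theta$ gives
\[
v_\theta(\rho)\leq v_\theta(0)+\frac{2|\rho|}{r_\theta}\bigl(M_\theta-v_\theta(0)\bigr).
\]
Hence there are $C_1$ and $\theta_0>0$ such that
\begin{equation}\label{E:bound}
\psi\bigl(\rho,\zeta_\theta(\rho^2-1)\bigr)\leq C_1\qquad\text{if }\ 0<|\theta|<\theta_0\ \text{ and }\ |\rho|<|\theta|^{-3/4}.
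\end{equation}
So far this holds for almost every $\theta$. For fixed $\rho$, the function $\psi(\rho,\cdot)$ is subharmonic or identically $-\infty$, and $\theta\mapsto\zeta_\theta(\rho^2-1)$ is a regular smooth arc. By (A4), the bound holds for every $\theta$.

\smallskip\noindent
\emph{Step 4: conclusion.}
Fix $c\in\C^*$ and consider the function
\[
v(\rho)=\phi\bigl(\rho^2-1,\ y_1(0)\rho+c\bigr)
\]
on $\C$. It is subharmonic or identically $-\infty$, and $v\leq C_c(1+|\rho|)^{1/4}$. Since $y_1'(0)\neq0$, for large $|\rho|$ the equation $\rho\,y_1(\rho\zeta)=y_1(0)\rho+c$ has a holomorphic solution
\[
\zeta(\rho)=\frac{c}{y_1'(0)\rho^2}\bigl(1+O(1/\rho)\bigr),
\]
and $v(\rho)=\psi(\rho,\zeta(\rho))$.

By \eqref{E:theta}, $\vartheta(\zeta(\rho),X\zeta(\rho))=-2k\zeta(\rho)(1+o(1))$. The left side does not depend on the sign of $X=\pm\sqrt{\rho^2-1}$, so it is a continuous function of $\rho$. Its real part changes sign on every large circle centered at $0$. Each such circle therefore contains a point $\rho$ at which $\zeta(\rho)=\zeta_\theta(\rho^2-1)$ for a real $\theta$ with $|\theta|$ comparable to $|\rho|^{-2}$. At that point $|\rho|<|\theta|^{-3/4}$, and \eqref{E:bound} gives $v(\rho)\leq C_1$.

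By Wiman's theorem (A5), $v$ is constant, and so $v\leq C_1$. The points $(\rho^2-1,\,y_1(0)\rho+c)$ with $c\neq0$ cover the complement of an algebraic curve in $\C^2$. Thus $\phi\leq C_1$ everywhere, and $\phi$ is constant.
\end{proof}

\section{Proof of the Forward Equidistribution Theorem}\label{S:forward}

Fix a current $\Theta$ of mass one, and let $K$ and $\eps_1$ be as in Proposition \ref{P:drift}.

\subsection{Summability away from the invariant lines}

\begin{prop}\label{P:sum}
$\sum_n\|\Theta_n\|_K<\infty$.
\end{prop}

\begin{proof}
Suppose that $c_N=\sum_{n\leq N}\|\Theta_n\|_K\to\infty$, and put
\[
\bar\Theta_N=c_N^{-1}\sum_{n\leq N}\Theta_n,\qquad\bar\sigma_N=\tilde S\wedge\bar\Theta_N .
\]
Fix $\eps=\eps_1$. By Proposition \ref{P:drift}, the integrals $\int f_\eps\,\dd\bar\sigma_N$ are bounded for large $N$. Let $0<b\leq\eps$. Outside $\NN$ we have $f_{\eps,b}\leq e^{\eps r_0}f_\eps$, and by Lemma \ref{L:shell}
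\begin{equation}\label{E:noflux}
\int_\NN f_{\eps,b}\,\dd\bar\sigma_N\leq Cc_N^{-1}\log(1/b)\longrightarrow0 .
\end{equation}
So Lemma \ref{L:weight}(i) gives
\[
\limsup_N\int f_{\eps,b}\,\omega\wedge\bar\Theta_N\leq C',
\]
with $C'$ independent of $b$. A subsequence of $\bar\Theta_N$ therefore converges on $\Omega$ to a current $\bar\Theta$. It has the following four properties.
\begin{itemize}
\item[(1)] $\bar\Theta\neq0$, because $K$ is compact and $\|\bar\Theta_N\|_K=1$.
\item[(2)] $\int_\Omega(|D|/\|x\|)^\eps\,\omega\wedge\bar\Theta\leq C'$. This follows by letting $b\to0$.
\item[(3)] $S\wedge\bar\Theta=0$ on $\NN\cap\Omega$, by \eqref{E:noflux} and (A1).
\item[(4)] $R_*\bar\Theta=d\cdot\bar\Theta$ on $\Omega$, because $d^{-1}R_*\bar\Theta_N-\bar\Theta_N=c_N^{-1}(\Theta_{N+1}-\Theta_0)\to0$.
\end{itemize}

By (2) and Skoda's theorem (A3), the extension of $\bar\Theta$ by zero across $L_0$ is a current on $\C^2=\CP^2\sm\Li$. We keep the same notation for it. In this chart $|D|/\|x\|=(1+|X|^2+|Y|^2)^{-1/2}$, and $\eps\leq1/4$. So (2) and Lemma \ref{L:lelong} provide a psh potential $\varphi$ of $\bar\Theta$ with $\varphi\leq C(1+|X|+|Y|)^{1/4}$.

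Let $\mathcal B_0\subset Q^{-1}(\NN)$ be a neighborhood of $b_0$ so small that $Q(\mathcal B_0\cap\Omega)\subset\Omega$. By (3) and (4), on $\NN\cap\Omega$ we have
\[
Q_*\bigl(Q^*S\wedge g_*\bar\Theta\bigr)=S\wedge R_*\bar\Theta=0 .
\]
So $Q^*S\wedge g_*\bar\Theta$ vanishes on $\mathcal B_0\cap\Omega$.

The map $g$ preserves $X$, and $\bar\Theta$ does not charge $L_0=\{X=0\}$. Hence $g_*\bar\Theta$ does not charge $L_0$. As $Q^*S$ has continuous potentials on $\mathcal B_0$, it follows from (A1) that $Q^*S\wedge g_*\bar\Theta$ does not charge $L_0$ either. Theorem \ref{T:liou} now gives $\bar\Theta=0$, contradicting (1).
\end{proof}

\subsection{Completing the proof}
Let $\kappa_n$ be the mass of $\Theta_n$ on $\Li$. Since $R_*[\Li]=d[\Li]$, the sequence $\kappa_n$ increases to a limit $\kappa$. By (A1), the restriction of $\sigma_n$ to $\Li$ is $\kappa_n\nu$. In particular, $m_n+\kappa_n\leq1$.

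By Propositions \ref{P:drift} and \ref{P:sum}, $\sum_n\int f_\eps\,\dd\sigma_n<\infty$ for each small $\eps$. This has two consequences. First, by Lemma \ref{L:weight}(i), $\Theta_n\to0$ on $\Omega$. Second, $E_N\to m_\infty$. So letting $N\to\infty$ in Proposition \ref{P:drift} gives
\[
E_p\leq m_\infty+C\Bigl(\sum_{n\geq p}\|\Theta_n\|_K+m_\infty-m_p+\eps\log\frac1\eps\Bigr).
\]
As $\eps\to0$, the function $f_\eps$ increases to $1$ on $\Omega$, so $E_p\to1-\kappa_p$. Letting then $p\to\infty$, we obtain $1-\kappa\leq m_\infty$. Therefore $m_n+\kappa_n\to1$, that is,
\begin{equation}\label{E:absorb}
\sigma_n\bigl(\CP^2\sm(\NN\cup\Li)\bigr)\longrightarrow0 .
\end{equation}

Any cluster value of $\Theta_n$ has the form $s[L_0]+(1-s)[\Li]$, with $1-s\geq\kappa$. Its intersection with $\tilde S$ gives mass $s$ to the compact set $\overline\NN$, so $s\geq m_\infty=1-\kappa$. Hence $s=1-\kappa$, and the convergence is proved.

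It remains to decide when $\kappa=0$. If $\Theta$ charges an exceptional curve, then $\kappa_n>0$ for some $n$. Conversely, a curve charged by $R_*\Theta$ is either the image of a curve charged by $\Theta$, or the image of a curve contracted by $\pi$. Since $g$ preserves $V/D$, a curve of the second kind is the image under $Q$ of one of the lines $\{D=\pm iV\}$. These lines pass through $b_0$. Near $b_0$, the preimage of $\Li$ under $R^n\circ Q$ is $\Li$ itself, so curves of the second kind are not exceptional. By induction, if $\Theta$ charges no exceptional curve, then neither does $\Theta_n$. In that case $\kappa=0$. \qed

\section{Proofs of the Slice and Coexistence Theorems}\label{S:slices}

\subsection{Proof of the Slice Theorem}
The curve $A$ meets $L_0$, so $\hat R^n$ does not vanish identically on it. Let $B_n$ be the divisor on $\tilde A$ of common zeros of the components of $\hat R^n$. Let $\gamma_n:\tilde A\to\CP^2$ be the holomorphic extension of $R^n\circ\iota$. Its image meets $L_0$, where $q$ is finite, so $\gamma_n^*S$ is defined. The identity $G\circ\hat R^n=d^nG$ gives
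\begin{equation}\label{E:slice}
\mu_A=d^{-n}B_n+d^{-n}\gamma_n^*S .
\end{equation}
The measures $d^{-n}B_n$ increase to an atomic measure $\mu^{\rm at}$ carried by $\iota^{-1}(I_\infty)$.

We claim that
\begin{equation}\label{E:claim}
d^{-n}(\gamma_n^*S)\bigl(\tilde A\sm\gamma_n^{-1}(\NN)\bigr)\longrightarrow0 .
\end{equation}
This is trivial if some $\gamma_n$ is constant, so assume that none is. Apply \S\ref{S:forward} to $\Theta=[A]/\deg A$. By induction, $(R_*)^n[A]\geq(\gamma_n)_*[\tilde A]$, and so
\[
d^{-n}(\gamma_n)_*(\gamma_n^*\tilde S)\leq(\deg A)\,\sigma_n .
\]
The set $\gamma_n^{-1}(\Li)$ is finite because $A$ is not exceptional, and $\gamma_n^*\tilde S$ has no atoms because $\tilde q$ is continuous. Thus \eqref{E:absorb} proves \eqref{E:claim} with $\tilde S$ in place of $S$. The measures $\gamma_n^*S$ and $\gamma_n^*\tilde S$ have the same total mass and agree on $\gamma_n^{-1}(\NN)$, so the claim follows.

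Let $\mathcal A$ be the set of points $x\in\tilde A\sm\iota^{-1}(I_\infty)$ such that, for some $n$, we have $\gamma_n(x)\in\Wl$ and the differential of $\Xi\circ\gamma_n$ at $x$ is nonzero. By Lemma \ref{L:bott}(b) this differential is complex linear, so $\Xi\circ\gamma_n$ is a local diffeomorphism at $x$. By Lemma \ref{L:bott}(c),
\begin{equation}\label{E:fub}
\gamma_n^*S=\frac1{2\pi}\int\gamma_n^*[\Delta_\theta]\,\dd\theta\qquad\text{on }\gamma_n^{-1}(\NN).
\end{equation}
Near $x$, therefore, both $\mathcal A$ and $\supp\mu_A$ coincide with the smooth arc $\{|\Xi\circ\gamma_n|=1\}$. There $\mu_A$ is the pullback of the measure $\dd\theta/(2\pi d^n)$ on the unit circle, so it has a positive smooth density.

By Sard's theorem for the smooth function $\arg(\Xi\circ\gamma_n)$, for almost every $\theta$ all points of $\gamma_n^{-1}(\Delta_\theta)$ lie in $\mathcal A$. Here we have also discarded the countably many $\theta$ for which this set meets $\iota^{-1}(I_\infty)$. So the measure \eqref{E:fub} is carried by $\mathcal A$. Together with \eqref{E:slice} and \eqref{E:claim}, this gives
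\[
\mu_A=\mu^{\rm at}+\mu_A|_{\mathcal A}.
\]

Finally, let $\mu'$ be a cluster value of the weighted zeros of $\hat Z_n$ on $\tilde A$. It has the same mass $\deg A$ as $\mu_A$. The divisor of $\hat Z_n$ dominates $B_n$, so $\mu'\geq\mu^{\rm at}$.

Near a point of $\mathcal A$, choose a local lift $\hat\iota$ of $\iota$ to $\C^3\sm\{0\}$. Every nearby point off the arc has an orbit converging to $e$ or $e'$, and $U+2V+W$ does not vanish at $e$ or $e'$. So $d^{-n}\log|\hat Z_n\circ\hat\iota|\to G\circ\hat\iota$ almost everywhere. These functions are subharmonic and locally uniformly bounded above, so they converge in $L^1_{\rm loc}$. Thus $\mu'=\mu_A$ near $\mathcal A$. We conclude that $\mu'\geq\mu_A$, and hence $\mu'=\mu_A$. \qed

\subsection{Proof of the Coexistence Theorem}
Let $\MM$ be the set of points $x\notin I_\infty$ such that, for some $n$, we have $R^n(x)\in\Wl$ and the differential of $\Xi\circ R^n$ at $x$ is nonzero. By Lemma \ref{L:bott}, near such a point $\Xi\circ R^n$ is a smooth submersion to $\C^*$, and
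\[
\MM=\{|\Xi\circ R^n|=1\},\qquad S=d^{-n}(R^n)^*S=\frac1{2\pi d^n}\int\bigl[\Xi\circ R^n=e^{i\theta}\bigr]\,\dd\theta .
\]
This proves (ii) and shows that $\MM$ is open in $\supp S$. Part (iii) follows from Lemma \ref{L:bott}(a) and \eqref{E:trap}.

By Crofton's formula, the trace measure $S\wedge\omega$ is the average of the slices $\mu_L$ over all lines $L$. Almost every line is not exceptional and avoids $I_\infty$. For such a line, $\mu_L$ is carried by the set $\mathcal A$ constructed above, and $\mathcal A\subset\MM$. This proves (i), and with it the density of $\MM$ in $\supp S$. Covering $\MM$ by countably many flow boxes shows that $S$ is laminar in the sense of \cite{BLS}. \qed

\subsection{Proof of Corollary \ref{C:phys}}
For $t\neq0$, the map $z\mapsto\Psi(z,t)$ parametrizes the conic $\{V^2=t^2UW\}$. This conic contains the fixed point $e\notin\Li$, so it is not exceptional. The polynomial $Z_n(\cdot,t)$ is monic of degree $2d^n$.

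For $z\neq0$, the map $t\mapsto\Psi(z,t)$ parametrizes the line $\{\xi=z^2\}$. The polynomial $Z_n(z,\cdot)$ has degree $d^n$ and leading coefficient $2z^{d^n}$. Suppose that this line is exceptional, so that $\xi\circ R^n\equiv1$ on it for some $n\geq1$. Looking at its intersection with $L_0$, we see that $z^2=e^{i\theta}$ for some real $\theta$. Expanding the diagonal entries of $M^l$ in powers of $V$ gives
\[
\eta=k\,\frac{V^2}{UW}\sum_{j=1}^{l-1}(l-j)(\xi^{-j}-\xi^j)+O(V^4).
\]
Since $k\geq2$, we have $\log(\xi\circ R^n/\xi^{d^n})=d^{n-1}\eta+O(V^4)$. Hence $\sum_j(l-j)\sin j\theta=0$. On the other hand,
\[
(2-2\cos\theta)\sum_{j=1}^{l-1}(l-j)\sin j\theta=l\sin\theta-\sin l\theta,
\]
and the right side vanishes only when $\sin\theta=0$. So $z^4=1$.

The Slice Theorem now gives the first assertions of (i). Distinct conics of our family meet only at $e$ and $e'$, and distinct lines meet only at $o$. None of these three points is in $I_\infty$, so only countably many of the curves meet $I_\infty$. This completes (i).

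Let $0<t<1$. By the Lee-Yang theorem \cite{LY}, all zeros of $Z_n(\cdot,t)$ lie on the unit circle. For $|z|=1$ the point $\Psi(z,t)$ has the representative $(\bar z,t,z)$, which satisfies
\[
W=\bar U,\qquad V\in\mathbb R,\qquad UW-V^2>0 .
\]
These conditions are preserved by $\hat Q$, and also by $\hat g$, in view of \eqref{E:g} and $\det M^l=(\det M)^l$. So $\Psi(z,t)\notin I_\infty$, and the limiting measure has no atoms. It is carried by $\mathcal A$, a one-dimensional submanifold contained in the circle and hence open in it. This proves (ii). \qed

\begin{rem}
The interpretation of $\frac12\Psi^*S$ as the LYF current, proved in \cite{BLR2} for $l=2$, follows for all $l$. Indeed, the functions $d^{-n}\log|Z_n|$ converge to $G(1,zt,z^2)$ near $\{z=0\}$, which $\Psi$ maps to $e$. By the above proof, any cluster value in $L^1_{\rm loc}(\C^2)$ differs from $G(1,zt,z^2)$ by a harmonic function on almost every line $\{t=\mathrm{const}\}$, so the two are equal. Since $\Psi$ is a local biholomorphism off $\{z=0\}$, the description of $S$ in the Coexistence Theorem carries over to the physical coordinates.
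\end{rem}

\section{The Julia set and the measure of maximal entropy for the DHL}\label{S:DHL}

In this section $k=l=2$. It is proved in \cite[\S4.1]{BLR2} that the Julia set $J_R$ equals $\supp S$.

\begin{cor}
We have $J_R=\overline\MM=\partial\Ws(e)=\partial\Ws(e')$. If a Fatou component lies in neither basin, then its boundary carries no mass of $S$.
\end{cor}

\begin{proof}
By the Coexistence Theorem, $J_R=\overline\MM$ is contained in the boundary of each basin. Conversely, a Fatou point in the closure of a basin lies in that basin, by the identity principle. So the boundaries lie in $J_R$. By part (iii) of that theorem, the closure of any other Fatou component is disjoint from $\MM$.
\end{proof}

By \cite{Gu}, $R$ has a unique measure of maximal entropy $\mu_{\max}$. It satisfies $R^*\mu_{\max}=8\mu_{\max}$ and does not charge algebraic curves. The critical temperature corresponds to a repelling fixed point $b_c$ of $R|_{\Li}$.

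\begin{thm}
The support of $\mu_{\max}$ contains the Julia set of $R|_{\Li}$. In particular, it contains $b_c$.
\end{thm}

\begin{proof}
Use the coordinates $(u,w)=(U/V,W/V)$, in which
\[
g(u,w)=\Bigl(\frac{u^2+1}{u+w},\frac{w^2+1}{u+w}\Bigr),\qquad Q(u,w)=(u^2,w^2).
\]
The map $R$ is holomorphic and open on $\{u+w\neq0\}$. By the pullback relation, a point of this set lies in $\supp\mu_{\max}$ whenever its image does.

Given $(u_2,w_2)$, choose $u_1,w_1,r$ with
\[
u_1^2=u_2,\qquad w_1^2=w_2,\qquad r^2=u_1w_1-1,
\]
and put $(u,w)=(u_1+r,w_1+r)$. A direct calculation shows that $R(u,w)=(u_2,w_2)$ unless $u+w=0$. The latter forces $(u_1-w_1)^2=-4$, which puts $(u_2,w_2)$ on a fixed algebraic curve. Start from a point of $\supp\mu_{\max}$ that is not on $L_0$, on this curve, or on any of its forward images. Then any choice of signs produces a backward orbit in $\supp\mu_{\max}$. The orbit is bounded, because the inverse branches grow like square roots.

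By the parallelogram law, we can choose the signs at each step so that
\[
|u_1+w_1|^2\geq|u_2|+|w_2|,\qquad|u|^2+|w|^2\geq|u_1|^2+|w_1|^2+2|r|^2 .
\]
Since $|r|^2\geq1-|u_1w_1|$, the second inequality gives $|u|+|w|\geq\sqrt2$. From the second step on, the first inequality then gives
\[
|u-w|=\frac{|u_2-w_2|}{|u_1+w_1|}\leq2^{-1/4}\,|u_2-w_2| .
\]
So the backward orbit accumulates at a finite point $x$ of $\Li$, and $x\in\supp\mu_{\max}$.

On $\Li$ the map is $u\mapsto((u^2+1)/2u)^2$. The preimages of a finite point are finite and nonzero, so all iterated preimages of $x$ in $\Li$ lie in $\supp\mu_{\max}$. The map is even, so $x$ has at least two distinct preimages and is not an exceptional point of $R|_{\Li}$. Its iterated preimages therefore accumulate on the whole Julia set of $R|_{\Li}$.
\end{proof}

\appendix

\section{Elements of potential theory}\label{A:pot}

Facts (A1)--(A3) are standard; see \cite[Ch.~III]{De}, and \cite{Si} for pullbacks.

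\smallskip\noindent
\textbf{(A1)} Pullback of currents by a dominant holomorphic map is weakly continuous. If $S'$ has continuous local potentials, then $S'\wedge\Theta$ depends continuously on the current $\Theta$. Its mass on a compact set is at most a constant times the mass of $\Theta$ on a given neighborhood of that set (the Chern-Levine-Nirenberg inequality).

If $\Theta$ does not charge a curve $\{s=0\}$, then neither does $S'\wedge\Theta$. Indeed, one can choose a convex increasing $\chi$ with $\chi(-\infty)=-\infty$ for which $\chi(\log|s|)$ is locally integrable with respect to $\Theta$. By the same inequality it is then locally integrable with respect to $S'\wedge\Theta$.

\smallskip\noindent
\textbf{(A2)} A current supported on a curve is a combination of the currents of integration on its components. Suppose that a closed submanifold of a complex surface is a real hypersurface fibered, by a smooth submersion, into connected complex curves. Then a current supported on it is the integral of the fibers with respect to a positive measure.

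\smallskip\noindent
\textbf{(A3)} (Skoda.) A current defined off a curve, with locally finite mass near the curve, extends by zero to a closed positive current.

\smallskip\noindent
\textbf{(A4)} If a subharmonic function $v$ is at most $C$ almost everywhere on a regular $C^1$ arc, then it is at most $C$ everywhere on the arc.

To see this, let $0$ be a point of the arc with $v(0)>-\infty$. The mean of $\log|z-a|$ over a short subarc starting at $0$ is at least $\log|a|-O(1)$, and it tends to $\log|a|$ as the subarc shrinks. By the Riesz representation and Fatou's lemma, the lower limit of the means of $v$ is at least $v(0)$.

\smallskip\noindent
\textbf{(A5)} (Wiman's theorem \cite[Ch.~6]{Ha}.) Let $v$ be subharmonic on $\C$, with $v\leq C(1+|\rho|)^s$ for some $s<1/2$. If the infimum of $v$ on the circle $|\rho|=r$ stays bounded above as $r\to\infty$, then $v$ is constant.

\smallskip
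The last fact is Lelong's construction of canonical potentials \cite[Ch.~3]{LG}. We include the proof in the form needed here.

\begin{lem}\label{L:lelong}
Let $\Theta$ be a current on $\C^2$ with $\int(1+\|y\|)^{-1/4}\,\omega\wedge\Theta<\infty$, where $\omega=\frac12\ddc\log(1+\|y\|^2)$. Then $\Theta=\ddc\varphi$ for a psh function $\varphi$ with $\varphi(x)\leq C(1+\|x\|)^{1/4}$.
\end{lem}

\begin{proof}
Let $\varphi_1$ be any potential of $\Theta$ on $\C^2$, and let $\mathsf m$ be its Laplacian. Let $\mathbb B_r$ be the ball of radius $r$. By Stokes' formula,
\[
\int_{\mathbb B_r}\ddc\|y\|^2\wedge\Theta=2(1+r^2)\int_{\mathbb B_r}\omega\wedge\Theta,
\]
so $\mathsf m(\mathbb B_r)\leq C(1+r)^{9/4}$. Put
\[
\varphi(x)=\frac1{4\pi^2}\int\Bigl(\frac1{1+\|y\|^2}-\frac1{\|x-y\|^2}\Bigr)\dd\mathsf m(y).
\]
For $\|y\|\geq2(1+\|x\|)$ the kernel is $O\bigl((1+\|x\|)\|y\|^{-3}\bigr)$, and everywhere it is at most $(1+\|y\|^2)^{-1}$. So $\varphi$ is subharmonic, has Laplacian $\mathsf m$, and satisfies the stated bound. By subharmonicity, the mean of $|\varphi|$ over $\mathbb B_r$ is also $O(r^{1/4})$.

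Since $\varphi-\varphi_1$ is harmonic, so are the coefficients of $\ddc\varphi-\Theta$. Their value at a point equals their average against a radial bump function of radius $r$ centered there. This average is $O(r^{-7/4})$, so the coefficients vanish.
\end{proof}

\section{Open Problems}\label{A:prob}

\begin{problem}[Other phases]
For the DHL, is the Fatou set the union of $\Ws(e)$ and $\Ws(e')$, as conjectured in \cite{BLR2}? The antiferromagnetic basin for odd $l$ shows that this cannot be deduced from the Coexistence Theorem alone.
\end{problem}

\begin{problem}[Speed]
Does the mass of $S$ outside $R^{-n}(\NN)$ decay exponentially? What is the Hausdorff dimension of $\supp S\sm\MM$?
\end{problem}

\begin{problem}[Other generating graphs]
Is the Green current laminar for every hierarchical lattice? The renormalization of the split diamond of \cite{BLR2} collapses no curve, so the argument of \S\ref{S:liou} does not apply to it.
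\end{problem}

\renewcommand\refname{References from dynamics and complex geometry}
\renewcommand\refname{References from mathematical physics}
\end{document}
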